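\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\SI}{\Sigma}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\title{Dimers on surface graphs and topological order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cimasoni and Reshetikhin formulated the dimer model as a quantum field theory on surface graphs. We show that on finely subdivided triangulations, this theory is topological at large distances. Consider the Moessner--Sondhi quantum dimer model, with two-dimer flips only, on an oriented surface $\SI$ of any genus and with any number of holes. For an interval of couplings ending at the Rokhsar--Kivelson point, we prove that there are exactly $2^{b_1(\SI)}$ low-lying states below a uniform spectral gap. These states are locally indistinguishable, they carry the loop operators of $\Z_2$ gauge theory, and static monomers are deconfined. We also determine the flip classes of dimer configurations, and show that the normalized Kasteleyn Pfaffians converge to the Arf invariants of the spin structures.
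\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The dimer configurations of a graph $\G$ embedded in a surface $\SI$ fall into sectors indexed by $H_1(\SI;\Z_2)$. In \cite{CR1,CR2}, Cimasoni and Reshetikhin expressed the weights of these sectors through Pfaffians indexed by spin structures, and showed that the model obeys the cutting and gluing rules of a quantum field theory. It is natural to ask which theory remains when the mesh tends to zero. For critical bipartite graphs, the answer is the compactified free field \cite{Dub,BLR,Bas}.

For the triangular lattice, the answer is expected to be a topological theory. The precise prediction concerns the quantum dimer model of Rokhsar and Kivelson \cite{RK}, given by the Hamiltonian
\[
H=-\sum_\rho F_\rho+v\sum_\rho F_\rho^2,
\]
where $F_\rho$ flips two parallel dimers around the rhombus $\rho$. Moessner and Sondhi \cite{MS} argued that for $v$ slightly below $1$, this model is a resonating valence bond liquid: it is gapped, its monomers are deconfined, and its ground states are told apart only by topology. They also conjectured that flips connect each sector on the torus, apart from the configurations without any flip. Such a liquid should be in the phase of the toric code \cite{Kit}. The signature of that phase is a space of ground states that depends only on the topology of the surface, and has dimension $4^g$ in genus $g$.

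A commuting variant on the kagome lattice is exactly solvable \cite{MSP}. On the triangular lattice, correlations at $v=1$ were computed in \cite{FMS,IIF,BE}. The closest earlier work is the recent preprint of Xu \cite{Xu}, which announces the gap, its stability and $\Z_2$ topological order near $v=1$ on isotropic and anisotropic triangular lattices. We claim no priority for the flat torus, and we use no result of \cite{Xu}. As far as we know, no such result was available in higher genus, where the lattice must be curved. As for connectivity, Kenyon and R\'emila \cite{KR} needed moves of two, three and four dimers in simply connected regions. Hartarsky, Lichev and Toninelli \cite{HLT} removed the last move for parallelograms.

\medskip

The present paper proves the prediction on every oriented surface, with any number of static monomers, for the Hamiltonian above and without auxiliary moves (Theorem \ref{thm:main}). The interval of couplings that we obtain is not explicit, and depends on the triangulation that is being subdivided. For closed surfaces, one consequence is that the Pfaffian attached in \cite{CR1} to a spin structure $\xi$ satisfies
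\[
\frac{\Pf(A^\xi(\G))}{Z(\G)}\longrightarrow\frac{\Arf(\xi)}{2^g}.
\]

The results are stated in Section \ref{sec:model}. In Section \ref{sec:flips}, we show that a single flippable rhombus suffices to realize any local change by flips. Section \ref{sec:monomers} bounds monomer correlations uniformly in the boundary condition. It rests on a positive commutator estimate, of the kind used for quantum Hall edge states \cite{FGW}. In Section \ref{sec:cut}, we deduce strong spatial mixing, following the idea of \cite{MOS} that a boundary layer can be cut in dimension two. Section \ref{sec:gap} proves the gap at $v=1$, starting from the bisection method for constrained dynamics of \cite{CMRT}. Section \ref{sec:phase} treats $v<1$ with the spectral flow, in the spirit of \cite{BHM,MZ}. The stability theorems of these papers do not apply as they stand, since the phase ends at $v=1$. Our argument uses the sign of the perturbation.

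Throughout, $c$ and $C$ are positive constants that may change from line to line. We write $\delta_n$ for any quantity that is $O(n^{-p})$ for every $p$, uniformly in all configurations involved.

\section{The quantum dimer model on surface graphs}
\label{sec:model}

\subsection{Surface graphs and sectors}

Fix a simplicial triangulation $T$ of a closed connected oriented surface of genus $g$. We call its vertices {\em tips}, and declare $k\ge0$ of them to be {\em holes}. Subdivide each face of $T$ into $L^2$ triangles in the standard way, and delete the holes. This gives a graph $\G$. The remaining triangles form a surface $\SI$ with $k$ boundary circles, and $b_1(\SI)=2g+\max(k-1,0)$. A hole is thus a static monomer. Away from the tips, $\G$ is locally the triangular lattice. The ball of radius $r$ about $v$ is denoted by $B_r(v)$.

We only consider values of $L$ for which the set $\D$ of dimer configurations (perfect matchings) of $\G$ is non-empty. Fix $D_0\in\D$. The {\em sector} of $\alpha\in H_1(\SI;\Z_2)$ is the set of those $D$ for which the cycle $D+D_0$ has class $\alpha$. Let $Z_\alpha$ be its cardinality, and $Z=|\D|$.

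A {\em rhombus} $\rho$ is a union of two adjacent triangles. It is {\em flippable} if two opposite sides are dimers, and the {\em flip} replaces them by the other two sides. Let $F_\rho$ be the operator on $\ell^2(\D)$ that flips $\rho$, and gives zero if $\rho$ is not flippable. We write the Hamiltonian at $v=1-\e$ as
\[
H_\e=H_0-\e N,\qquad H_0=\sum_\rho(F_\rho^2-F_\rho),\qquad N=\sum_\rho F_\rho^2.
\]
Note that $H_0$ is the Laplacian of the graph of flips. Let $\A(U)$ be the algebra generated by the flips and by the occupation numbers of the edges inside a set $U$ of vertices.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Given $T$, there exist $\gamma,\e_0,C>0$ such that the following holds for every choice of holes, all large $L$, and all $0\le\e\le\e_0$.
\begin{enumerate}
\item[(i)] Each sector consists of one flip class $\Omega_\alpha$ and at most $C$ exceptional configurations. Moreover, $Z_\alpha/Z=2^{-b_1(\SI)}+\delta_L$.
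\item[(ii)] On $\ell^2(\Omega_\alpha)$, the lowest eigenvalue $E_\alpha$ of $H_\e$ is simple, with a positive unit eigenvector $\psi_\alpha$, and there is no other eigenvalue below $E_\alpha+\gamma$. On the exceptional configurations, $H_\e\ge E_\alpha+\e L^2/C$.
\item[(iii)] We have
\[
E_\alpha=e\,|V(\G)|+\sum_{o\text{ tip}}e_o+\delta_L,
\]
where $e$ depends only on $\e$, and $e_o$ depends only on $\e$, on the degree of $o$, and on whether $o$ is a hole.
\item[(iv)] If $A\in\A(B_{L/400}(v))$ has norm $1$, then the matrix $\langle\psi_\alpha,A\psi_\beta\rangle$ is scalar up to $\delta_L$. Two such observables with bounded supports at distance $r$ have truncated correlation $\delta_r$ in $\psi_\alpha$.
\item[(v)] Fix a simple closed curve $\ell$ avoiding the tips, and a neighborhood of $\ell$. There is an operator $X_\ell$ of norm at most $1$, acting only on the edges in this neighborhood, such that $\|X_\ell\psi_\alpha-\psi_{\alpha+[\ell]}\|=\delta_L$ for all $\alpha$.
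\end{enumerate}
\end{thm}

For fixed $\e\in(0,\e_0]$ and large $L$, the spectrum of $H_\e$ therefore starts with exactly $2^{b_1(\SI)}$ eigenvalues within $\delta_L$ of each other, followed by a uniform gap. By (iii), monomers at distance of order $L$ cost a bounded energy and do not interact. Let $X'_m$ be the sign given by the parity of the number of dimers crossing a curve $m$. By (v), the relations $X_\ell X'_m=(-1)^{\ell\cdot m}X'_mX_\ell$ of $\Z_2$ gauge theory hold on the low-lying states, up to $\delta_L$.

Suppose that $\SI$ is closed, and let $q_\xi$ be the quadratic form of a spin structure $\xi$. By \cite{CR1}, the corresponding Pfaffian, normalized so that $D_0$ has sign $+$, is $\Pf(A^\xi)=\sum_\alpha(-1)^{q_\xi(\alpha)}Z_\alpha$. Since $\sum_\alpha(-1)^{q_\xi(\alpha)}=2^g\Arf(\xi)$, part (i) gives the following.

\begin{cor}
For every spin structure $\xi$, $\Pf(A^\xi)/Z=2^{-g}\Arf(\xi)+\delta_L$.\qed
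\end{cor}

\section{Flips in the plane}
\label{sec:flips}

In this section, $D$ is a dimer configuration of the infinite triangular lattice. The vertices are the points $(x,y)\in\Z^2$ with $x\equiv y\pmod 2$, and neighbors differ by $(\pm2,0)$ or $(\pm1,\pm1)$. A {\em gap} is the strip between two consecutive rows. A vertex points up, points down, or is horizontal, according to its dimer. We write $D\sim D'$ if finitely many flips lead from $D$ to $D'$.

\subsection{Triangles and butterflies}

\begin{lem}\label{lem:basic}
Suppose that $u=(0,0)$ points up and $v=(2,0)$ does not point down. Then flips can create the dimer $uv$, unless $D$ contains $u(1,1)$ and $v(4,0)$. These flips involve only $u$, $v$, $(4,0)$, and vertices with $1\le y\le3$ and $y-2\le x\le6-y$.
\end{lem}
\begin{proof}
Suppose first that $v$ points up. If the two dimers are parallel, flip them. Otherwise they are $u(-1,1)$ and $v(3,1)$. Then $(1,1)$ points up, and its dimer can be flipped with one of them. This makes them parallel.

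In the remaining case, $D$ contains $u(-1,1)$ and $v(4,0)$. If $(3,1)$ is not horizontal, then $(1,1)$ and $(3,1)$ both point up, and the first case matches them together. Now flip the horizontal dimer at $(3,1)$ with $v(4,0)$, and apply the first case again.
\end{proof}

A triangle of side $2$ has two matchings, and exchanging them is a {\em triangle move}. A {\em butterfly} is a rhombus with a triangle attached to each side. It also has two matchings, and exchanging them is a {\em butterfly move}. These are the moves of \cite{KR}. The two {\em guards} of a butterfly are the translates of its short diagonal by twice that diagonal.

\begin{lem}\label{lem:triangle}
In any configuration, a triangle move can be realized by flips. So can a butterfly move, provided that one of the guards is not a dimer.
\end{lem}
\begin{proof}
Name the vertices as follows, with $a=(0,0)$, $b=(2,0)$ and $d=(1,1)$:
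\[
\begin{array}{ccccccc}
 & &f& & & & \\
 &d& &e& &k& \\
a& &b& &c& &l\\
 &p& &q& &r& \\
 & &m& & & &
\end{array}
\]
The triangle $acf$ has the matchings $P=\{ad,bc,ef\}$ and $P'=\{ab,ce,df\}$. Call a matching $M$ of its complement {\em bad} if $P\cup M\not\sim P'\cup M$. Flips in $M$ preserve badness. We denote a flip by its rhombus.

{\em Step 1.} If $pq\in M$, then $M$ is not bad: use the flips $bcqp$, $adbp$, $dbef$, $becq$, $apqb$.

{\em Step 2.} Let $M$ be bad. We claim that flips bring it to contain $pm$ and $qr$, or the mirror image of this pair. We then say that the bottom side {\em points to} $c$, respectively to $a$.

Suppose that $p$ and $q$ are both horizontal. By Step 1, they are matched outwards. Either one of $(0,-2)$ and $m$ is horizontal, or both point down and Lemma \ref{lem:basic} makes them so. One more flip makes $p$ or $q$ point down. By symmetry, we may thus assume that $p$ points down. By Step 1, the exception in Lemma \ref{lem:basic} must occur, which is the claim.

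These flips lie below the bottom side, and within $x+y\le4$, $x-y\ge0$. The three regions of this kind are disjoint, so all three sides can be treated simultaneously.

{\em Step 3.} If $pm,qr\in M$, the flips $bcrq$, $pbqm$, $adbp$, $dbef$ give
\begin{equation}\label{eq:butterfly}
P\cup\{pm,qr\}\sim\{ap,be,cr,qm,df\}.
\end{equation}
Suppose that also $kl\in M$. Continuing with $cklr$ and $bcke$, we reach $\{ap,bc,qm\}\cup\{df,ek,rl\}$. Starting from $P'$, the flips $eklc$ and $clrq$ lead to $\{ab,cq,pm\}\cup\{df,ek,rl\}$. So if $M$ is bad, we obtain a bad matching of the complement of the triangle $acm$, whose top side points to $c$.

{\em Step 4.} In a bad matching, two sides cannot point to the same corner. Indeed, if the bottom and right sides point to $c$, then $M$ contains $pm$, $qr$, $kl$ and $(4,2)(6,2)$. After Step 3, flip $ek$ with $(4,2)(6,2)$, and then $df$ with $e(4,2)$. This creates $de$, contradicting Step 1 for $acm$.

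Hence the sides point cyclically, say the bottom one to $c$, the right one to $f$, and the left one to $a$. Then $M$ contains $k(6,2)$ and $(-1,1)(-2,0)$. Lemma \ref{lem:basic}, applied along the line $kl$, creates $kl$ by flips in $x+y\ge6$. Apply Step 3, and then Step 2 to the two lower sides of $acm$. Since its top side points to $c$, its left side must point to $a$. This means that $(-1,-1)(-2,0)$ is a dimer. But the flips of Step 2 for these two sides lie in $y\le0$, so $(-1,1)(-2,0)$ is still a dimer. This contradiction proves the first statement.

For the second one, $\{ab,ce,pm,qr\}$ and $\{ap,be,cr,qm\}$ are the matchings of a butterfly with guard $d(0,2)$. If this guard is not a dimer, then $df$ is one, up to symmetry. Now combine (\ref{eq:butterfly}) with a triangle move.
\end{proof}

\subsection{Staggered configurations}

Set $\chi(x,y)=(x+3y)/2\bmod4$. Let $S$ match $v$ to $v+(2,0)$ if $\chi(v)=0$, and to $v+(-1,1)$ if $\chi(v)=2$. This configuration has no flippable rhombus. It is invariant under the half-turn about the midpoint of any dimer, and under a glide reflection exchanging its two directions. Its twelve images under lattice symmetries are the {\em staggered} configurations. Each edge lies in two of them.

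Let $Y$ be a union of dimers of $D$. Call a dimer {\em frozen} if no sequence of flips and triangle moves avoiding $Y$ removes it.

\begin{lem}\label{lem:frozen}
Suppose that $h=(0,0)(2,0)$ is frozen, and that $Y$ has no vertex with $0\le x\le7$, $|y|\le4$. Then, up to the reflection $y\mapsto-y$, the four dimers
\[
(1,1)(0,2),\quad(3,1)(4,0),\quad(1,-1)(2,-2),\quad(3,-1)(5,-1)
\]
of $S$ belong to $D$ and are frozen.
\end{lem}
\begin{proof}
Consider any reachable configuration. The vertex $(1,1)$ is not horizontal, so it points up. If $(3,1)$ points down, then $(1,1)$ is matched to $(0,2)$, since otherwise a triangle move removes $h$. If not, Lemma \ref{lem:basic} forces $(1,1)(2,2)$ and $(3,1)(5,1)$. The same alternative holds below $h$.

The first option cannot occur on both sides, as it uses $(4,0)$. If the second occurs on both sides, then $(4,0)(6,0)$ is a dimer, and flipping it with $(3,1)(5,1)$ violates the alternative. So one of the two stated patterns occurs. They differ in four dimers, so no move leads from one to the other.
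\end{proof}

If $h$ is far from $Y$, the lemma applies at both ends of $h$. All dimers adjacent to $h$ are then frozen, and lie with $h$ in one staggered configuration. Two adjacent dimers lie in at most one staggered configuration, so this conclusion propagates. We draw three consequences.
\begin{enumerate}
\item[(F1)] If no sequence of flips removes a given dimer, then $D$ is staggered. (Take $Y=\emptyset$ and use Lemma \ref{lem:triangle}.)
\item[(F2)] There is $C$ such that if $B_C(v)$ contains no flippable rhombus, then $D$ is staggered on $B_{10}(v)$. (This follows from (F1) by compactness.)
\item[(F3)] A butterfly move can be realized by flips, unless $D$ agrees with a staggered configuration at all distances larger than $C$ from the butterfly.
\end{enumerate}
To check (F3), let $Y$ be the butterfly. If a guard can be removed, remove it, make the move by Lemma \ref{lem:triangle}, and undo the removal. Otherwise, take the guard as $h$, with $Y$ in $x\le-1$. Lemma \ref{lem:frozen} yields frozen horizontal dimers further and further to the right, and the propagation starts from those.

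\subsection{Connectivity}

In this subsection, a {\em move} is a flip, a triangle move or a butterfly move.

\begin{lem}\label{lem:push}
Let $A$ be a finite set of vertices. Moves within bounded distance of $A$ can make all vertices of $A$ horizontal.
\end{lem}
\begin{proof}
Let $h$ be a dimer crossing a gap. We show that moves near $h$ can remove it, without creating a dimer across this gap to its left. By symmetry, $h=(0,0)(1,1)$. Set $v=(3,1)$ and $w=(2,0)$.

If $v$ does not point up, Lemma \ref{lem:basic}, upside down, creates $(1,1)v$. If $w(1,-1)$ is a dimer, flip it with $h$. In both situations we are done, so we assume at each stage that neither occurs. By Lemma \ref{lem:basic} for $v$ and $(5,1)$, we may also assume that either $(5,1)$ points down, or $v(4,2)$ and $(5,1)(7,1)$ are dimers. Three cases remain.

(a) {\em $(4,0)(5,1)$ is a dimer.} Then so is $w(3,-1)$. If $v(4,2)$ is a dimer, a flip makes $v$ point down. If $v(2,2)$ is, a butterfly move removes $h$.

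(b) {\em $w(4,0)$ is a dimer.} If $v(2,2)$ is one, a triangle move removes $h$. So let $v(4,2)$ be a dimer. If $(5,1)(6,0)$ is one, a triangle move creates $wv$. Otherwise $(5,1)(7,1)$ is a dimer, and we look at the partner of $(6,0)$. If it is $(8,0)$, a flip creates $(5,1)(6,0)$. If it is $(5,-1)$, a butterfly move creates $wv$. If it is $(7,-1)$, Lemma \ref{lem:basic}, rotated by $\pi$, creates $(4,0)(6,0)$, and a flip leads to (a).

(c) {\em $w(3,-1)$ is a dimer and $(4,0)$ does not point up.} Lemma \ref{lem:basic} leads to (b), unless $(4,0)(6,0)$ is a dimer. In that case so is $(5,1)(7,1)$, and a flip leads to (a).

Working from left to right, we can thus clear any finite part of a gap. Each move above uses only gaps that are already crossed by a dimer within distance $20$ of $h$, and only rows $-3$ to $4$. For $j=1,\dots,10$ in turn, clear the gaps of index $j$ modulo $10$ within distance $50(11-j)$ of $A$. No step undoes an earlier one, and the lemma follows.
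\end{proof}

Suppose that both ends of a non-horizontal dimer are followed on the right by horizontal dimers. Then two flips translate it by $(4,0)$, and leave horizontal dimers behind it. We call this a {\em slide}.

\begin{lem}\label{lem:words}
Two configurations that differ in finitely many edges are connected by moves.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:push} to a frame around the difference, with the same moves in both configurations. The frame can be as thick as we like, for a fixed inner region. Slide the non-horizontal dimers of the inner region into the right part of the frame, rightmost first, until their abscissae are far apart. Reading their gaps from left to right gives a word in letters $s_y$.

Each letter shifts the horizontal dimers of its two rows by one vertex. So the word determines each dimer up to translation by $(4,0)$, and hence the configuration up to slides. Equal consecutive letters are parallel dimers, so $s_y^2=1$ by slides and a flip. Letters $s_y,s_z$ with $|y-z|\ge2$ commute by slides.

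At any place in the word, consider the slopes that a next dimer would have in gaps $0$ and $1$. The letter $s_0$ changes only the second slope, and $s_1$ only the first. So the word $(s_0s_1)^2$ runs through all four pairs of slopes. The flip of $(2,0)(1,1)$ with $(3,1)(2,2)$ gives $s_0s_1=s_1s_0$ for one initial pair. By conjugation, this holds for all four.

Hence only the parity of the number of each letter matters. It is the same for both configurations, since their difference crosses each gap an even number of times.
\end{proof}

\begin{thm}\label{thm:flips}
If $D$ and $D'$ differ in finitely many edges and neither is staggered, then $D\sim D'$. Moreover, for each $r$ there is $r'$ with the following property. If $D,D'$ differ only inside $B_r(v)$, and each has a flippable rhombus there, then they are connected by flips inside $B_{r'}(v)$.
\end{thm}
\begin{proof}
The second statement follows from the first by compactness. The first follows from Lemmas \ref{lem:triangle} and \ref{lem:words} and from (F3), unless $D$ and $D'$ are finite modifications of a staggered configuration, say of $S$.

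In that case, we claim that there are butterflies $W$ of $S$, arbitrarily far away, whose move in $D$ can be realized by flips. By (F1), some sequence of flips removes a horizontal dimer of $S$ whose midpoint has $|x|\ge n$, where $n$ is large. Take a shortest such sequence. By symmetry, this dimer $h$ lies on the right. Translate it to $(0,0)(2,0)$. It is a guard of the butterfly
\[
W=\{(3,-1)(5,-1),\ (5,1)(7,1),\ (3,1)(4,0),\ (6,0)(7,-1)\}\subset S.
\]
By minimality, the horizontal dimers of $S$ to the right of $h$ were never removed. To flip a dimer, a common neighbor of its ends must be covered by a parallel dimer. For the last two dimers of $W$, these neighbors are covered by $h$ and by horizontal dimers to its right. So the sequence removes $h$ without touching $W$. Make the move at $W$ and undo the sequence. This proves the claim.

Fix moves leading from $D$ to $D'$. Choose $W$ for $D$ far from them, and then $W'$ for $D'$ much further. Denoting butterfly moves by superscripts, we get
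\[
D\sim D^W\sim D'^{\,W}\sim D'^{\,W,W'}\sim D'^{\,W'}\sim D'.
\]
The three middle steps hold by (F3), since a distant defect is present in each.
\end{proof}

\section{Monomers and Kasteleyn matrices}
\label{sec:monomers}

\subsection{Boxes with boundary conditions}

A {\em box} $R$ is the vertex set of a lattice parallelogram. We draw it with horizontal rows, and call its other lines columns. Its {\em size} $n$ is the length of its longer side. It is {\em fat} if the shorter side is at least $\max(50,n^{1/10})$. Let $\dep(v)$ be the distance from $v$ to the boundary of $R$, and let $E(R)$ be the set of boundary vertices at distance at least $10$ from the corners.

A {\em domain} is a subset $\La\subset R$ that contains all interior vertices and has no isolated vertex. Only an acute corner could be isolated. We write $Z(\La)$ for the number of matchings of a set $\La$, and $P_\La$ for the uniform measure on them.

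\begin{lem}\label{lem:exist}
Let $\La$ be a domain in a box with sides at least $50$. Let $X$ consist of at most four vertices of depth at least $60$, lying in two consecutive rows. If $|\La\setminus X|$ is even, then $Z(\La\setminus X)>0$.
\end{lem}
\begin{proof}
If $X\neq\emptyset$, cut the box between the two rows, and put one dimer across the cut if both halves are odd. This reduces the lemma to the case $X=\emptyset$.

If an acute corner has no neighbor in the next row, match it horizontally. The two bottom rows, read by increasing abscissa, now form a path. So do the two top rows, and each other row. Match each path, leaving one monomer if it is odd. In a single row, the monomer can be any vertex of a given parity. In the bottom path, it can be found among any three consecutive vertices of the upper row. Indeed, either two of them have opposite parities in the path, or deleting the middle one leaves a path. The same holds at the top.

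Now pass the monomers row by row towards the middle row. A monomer has two neighbors in the next row. If that row has its own monomer, put it at one of these neighbors and match the two. Otherwise, match the monomer to a neighbor, whose partner becomes the new monomer. One choice moves it to the left and the other to the right, so we can steer it. At most two monomers arrive next to the middle row, and we keep them apart. Each has neighbors of both parities there, so we can match them so as to cut that row into even paths.
\end{proof}

We shall use this lemma in two ways. First, any matching can be changed inside a box of side $130$ so as to {\em plant} a flippable rhombus at its center. Such a rhombus thus has conditional probability at least $c$, given the dimers that are not inside the box.

Secondly, let $\La_2$ be an even set as in the lemma, and let $\La_1\subset R$ differ from it in a set of diameter at most $t$. Then
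\begin{equation}\label{eq:surgery}
Z(\La_1)\le C(t)\,Z(\La_2).
\end{equation}
To see this, erase the dimers inside a bounded sub-box that contains all vertices of $R$ within distance $200$ of the difference, and fill it again using the lemma. No corner is isolated, since near it the set to be filled agrees either with $\La_2$ or with a set that was matched. This map is local and boundedly many-to-one.

\subsection{The Kasteleyn operator in a half-plane}

Orient the horizontal edges to the left in even rows and to the right in odd rows. Orient all other edges upwards, except the edges $(x,y)(x-1,y+1)$ with $y$ even. This is a Kasteleyn orientation. Let $K$ be its skew-symmetric matrix. Translations and rotations change $K$ only by conjugation with a diagonal matrix of signs. We have $|\Pf K_\La|\le Z(\La)$ for every finite set $\La$, with equality for domains by Kasteleyn's theorem.

On functions $e^{ikx/2}\phi(y)$, the operator $iK$ acts as a Jacobi matrix $M(k)$. Up to phases that do not depend on $k$, its entries are
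\[
M_{y,y}=(-1)^yd,\qquad M_{2j,2j+1}=a,\qquad M_{2j+1,2j+2}=b,
\]
where $a=2\sin\frac k2$, $b=2\cos\frac k2$ and $d=ab=2\sin k$. The diagonal and off-diagonal parts anticommute, so
\[
M^2\ge d^2+(|a|-|b|)^2=d^2-2|d|+4\ge3.
\]
Hence $G=K^{-1}$ is bounded, and its entries decay exponentially.

The {\em current} of a real function $\psi$ is the flow $K(u,v)\psi(u)\psi(v)$. Its divergence is $\psi\cdot K\psi$.

\begin{lem}\label{lem:half}
Let $\psi$ be a real function supported in $y\ge0$, with $|\psi|\le Ce^{-cy}$ and $K\psi=0$ for $y\ge1$. If its current through every vertical line is zero, then $\psi=0$.
\end{lem}
\begin{proof}
We first show that for $\phi\in\ell^2(\{y\ge0\})$, uniformly in $k$,
\begin{equation}\label{eq:mourre}
\langle\phi,M'(k)\phi\rangle+C\|1_{y\ge1}M(k)\phi\|^2\ge c\|\phi\|^2.
\end{equation}
By compactness, it suffices to treat a fixed $k\in[-\pi,\pi]$. The operator $1_{y\ge1}M$ on the half-line is Fredholm, because $M$ is invertible on the line. So we only need $M'$ to be positive on its kernel. For $k=0$ and $k=\pm\pi$, the kernel is spanned by the unit vector at $y=0$, respectively $y=1$, where $M'$ has the entry $2$. Since $M(-k)$ is conjugate to $-M(k)$ by a fixed matrix of signs, we may assume $0<k<\pi$.

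Look for solutions with $\phi(0)=1$ and $\phi(y+2)=\lambda\phi(y)$, and set $\nu=d+a\phi(1)$. The equations at $y=1,2$ give
\[
\nu=d+\frac{a^2}{d+b^2/\nu},\qquad\lambda=-\frac d{d\nu+b^2}.
\]
The first one is equivalent to $\nu-b^2/\nu=2\sin k-2\cot k$. It has two roots of opposite signs, and the two values of $\lambda$ have product $1$. The kernel is therefore spanned by the solution with $\nu>0$, and then $\nu>d$. Differentiating $M\phi=\nu1_{y=0}$ on the half-line gives $\langle\phi,M'\phi\rangle=\nu'$. Finally,
\[
\Big(1+\frac{b^2}{\nu^2}\Big)\nu'=2\cos k+\frac2{\sin^2k}-\frac d\nu>2\cos k+2\cos^2k+1>0.
\]
This proves (\ref{eq:mourre}).

Let $f=e^{-\eta|x|}\psi$. Then $\|1_{y\ge1}Kf\|\le C\eta\|f\|$. Summing the currents through the lines $x=t+\frac12$ with weights $e^{-2\eta|t|}$ gives $|\langle f,[K,x]f\rangle|\le C\eta\|f\|^2$. The Fourier transform of $[K,x]$ is $2M'(k)$, up to a fixed sign. For small $\eta$, inequality (\ref{eq:mourre}) forces $f=0$.
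\end{proof}

\subsection{Monomers on the boundary}

\begin{prop}\label{prop:boundary}
Let $\La$ be an odd domain in a fat box $R$, and set $z(x)=Z(\La\triangle\{x\})$. Then $z(x)\le Cz(x')$ for all $x,x'\in E(R)$, where $C$ is an absolute constant.
\end{prop}
\begin{proof}
By (\ref{eq:surgery}), we may assume that $R$ is large. Let $m=\max z$. Let $\psi(v)=\pm\Pf K_{\La\setminus v}$ be the cofactor vector of $K_\La$, extended by zero. Then $K\psi=0$ on $\La$. For $x\in E(R)$, we have $z(x)=|\psi(x)|$ if $x\in\La$, and $z(x)=|K\psi(x)|$ otherwise. By (\ref{eq:surgery}),
\begin{equation}\label{eq:near}
|\psi(v)|\le C(t)z(x)\quad\text{for $v$ within distance $t$ of $x$.}
\end{equation}
In particular $|K\psi|\le Cm$. Since $\psi=GK\psi$, we get $|\psi(v)|\le Cme^{-c\dep(v)}$.

The current of $\psi$ has no divergence. Let $I$ be its flux through a dual path from the outside of $R$ to the center. Since $R$ is fat, the endpoint of this path can be moved to any point of comparable depth at the cost of an error $o(1)m^2$. We make two observations, for a fixed $\theta>0$.

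(A) {\em If $|I|\ge\theta m^2$ and $R$ is large enough, then $\min z\ge c(\theta)m$.} Indeed, compute $I$ along a path that enters $R$ at $x$, and whose depth grows linearly. By (\ref{eq:near}),
\[
|I|\le C(t)z(x)^2+Ce^{-ct}m^2+o(1)m^2\quad\text{for every }t.
\]

(B) {\em If $z(x)\ge\theta m$, where $x$ is far enough from the corners and $R$ is large enough, then $|I|\ge c(\theta)m^2$.} Otherwise, take a sequence of counterexamples and move $x$ to the origin, with its side on row $0$. A subsequence of $\psi/m$ converges to a non-zero function that contradicts Lemma \ref{lem:half}.

Fix $x_1,\dots,x_4\in E(R)$ next to the four corners, and $x_0$ in the middle of a side. If $m$ is attained far from the corners, all values of $z$ are comparable, by (A) and (B). If not, we can use (\ref{eq:surgery}). So for every odd domain,
\begin{equation}\label{eq:corner}
m\le C\max_{1\le i\le4}z(x_i).
\end{equation}
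For $J\subset\{x_1,\dots,x_4\}$, let $\La_J$ be the odd one among the domains $\La\triangle J$ and $\La\triangle J\triangle\{x_0\}$. Let $z_J=Z(\La_J\triangle\{x_0\})$ and $z^*=\max_Jz_J$. The function $z$ of $\La_J$ equals $z_J$ at $x_0$, and $z_{J\triangle\{x_i\}}$ at $x_i$. By (\ref{eq:corner}), it is at most $Cz^*$ everywhere. By (B) and (A), the inequality $z_J\ge\theta z^*$ therefore implies $z_{J\triangle\{x_i\}}\ge c(\theta)z^*$.

Starting from a maximizer, four such steps give $z_\emptyset\ge cz^*$. For $\La$ itself, this means $z(x_0)\ge cm$. We conclude by (B) and (A).
\end{proof}

\subsection{Moving monomers}
\label{sub:moving}

Let $R$ be a fat box and $x,x'\in E(R)$. Consider partial matchings that cover the interior of $R$. Fix the dimers that are not inside $R$, and apply Proposition \ref{prop:boundary}. We obtain a boundedly many-to-one map that reverses, for both $x$ and $x'$, the property of being matched inside $R$. If one of them was matched to the outside, we also delete that dimer, so that the monomer appears at a neighbor. In this way, a pair of monomers can be created or annihilated, or a monomer can be carried from $x$ to $x'$, at bounded cost.

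\begin{cor}\label{cor:monomer}
If $\La$ is an even domain in a fat box, then $Z(\La\setminus\{u,v\})\le CZ(\La)$ for all $u,v\in\La$.
\end{cor}
\begin{proof}
If $u$ and $v$ are at bounded distance, use (\ref{eq:surgery}). Otherwise, use the same local map to move each of them to depth at least $60$. They then lie in $E(R')$, on opposite sides, for a fat box $R'$ in the interior of the given one. Annihilate them in $R'$.
\end{proof}

Next, let $\ell$ be a simple closed lattice polygon with a bounded number of sides, each of length at least $100$. Along a side of length $n$, place a box that extends by $20$ on one bank and by $\max(50,n^{1/10})$ on the other. Assume that each of these {\em corridors} stays away from the corners of $\ell$ other than its own two. Create two monomers at the ends of the first side, carry one of them around $\ell$, and annihilate them along the last side. If a monomer lands at a neighbor of its target, adjust the end of the next corridor. We call the result the {\em winding map} of $\ell$. It is boundedly many-to-one, it acts only near the corridors, and it adds to the matching a cycle homologous to $\ell$.

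Suppose that an annulus contains $j$ such polygons, parallel to its core, with corridors well apart from each other. Fix the dimers that are not inside the annulus. The remaining matchings split into two homology classes, and
\begin{equation}\label{eq:balanced}
\text{each class has probability }\tfrac12+O(e^{-cj}).
\end{equation}
Indeed, condition also on the dimers away from the corridors. The class is then a sum of $j$ independent bits. By the winding maps, each bit takes both values with probability at least $c$.

In $\G$, an annulus around a fixed simple closed curve contains $\sqrt L$ such polygons, at distance $L^{1/4}$ from each other. Such curves generate $H_1(\SI;\Z_2)$. This proves that $Z_\alpha/Z=2^{-b_1(\SI)}+\delta_L$.

\section{Cutting and gluing}
\label{sec:cut}

Let $U$ be a box avoiding the tips, or a ball about a tip. Two configurations lie in the same {\em fiber} of $U$ if their sum is the boundary of a set of triangles inside $U$. To {\em resample} $U$ is to choose a uniform element of the fiber. The corresponding averaging operator $\Pi_U$ is an orthogonal projection.

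When we couple two configurations $D,D'$, we keep track of a {\em discrepancy}, that is, a $2$-chain $\tau$ modulo $2$ with $\partial\tau=D+D'$ in the region considered. Resampling $U$ changes $\tau$ only inside $U$. The {\em outer triangles} of $U$ are those that meet $U$ and are not inside it.

\subsection{The bulk of a box}

\begin{lem}\label{lem:bulk}
Let $\La,\La'$ be even domains in a fat box, and let $A_0$ be a set of interior vertices. The laws of the dimers covering $A_0$ under $P_\La$ and $P_{\La'}$ are at total variation distance at most $C\sigma^4$, where $\sigma=\sum_{u\in A_0}e^{-c\dep(u)}$.
\end{lem}
\begin{proof}
We may assume that $A_0$ has depth at least $3$. The entries of $G_\La=K_\La^{-1}$ are bounded, by Corollary \ref{cor:monomer}. With $K_1=1_{\La^c}K1_\La$ and $K_2=1_\La K1_{\La^c}$, we have
\[
G_\La-G=GK_1G+GK_1G_\La K_2G\quad\text{on }\La\times\La.
\]
Hence $|G_\La-G_{\La'}|(u,v)\le Cw(u)^2w(v)^2$, where $w=e^{-c\dep}$ and $c$ is small.

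Let $\eta$ be the set of dimers covering $A_0$, and let $A$ be the set of their ends. By Jacobi's identity, $P_\La(\eta)=|\Pf G_1|$ with $G_1=(G_\La)_A$, as in \cite{Ken}. Setting $G_2=(G_{\La'})_A-G_1$, we get
\[
\big(P_{\La'}(\eta)/P_\La(\eta)\big)^2=\big|\det\big(1+(wG_1^{-1}w)(w^{-1}G_2w^{-1})\big)\big|.
\]
Now $|\det(1+B)|\ge1-\|B\|_1$, and the trace norm is at most the sum of the moduli of the entries. Therefore
\[
1-P_{\La'}(\eta)/P_\La(\eta)\le C\sigma^2\sum_{u,v\in A}w(u)w(v)|G_1^{-1}(u,v)|.
\]
By the Schur formula, $G_1^{-1}$ is the restriction of $K-KK_{\La\setminus A}^{-1}K$ to $A$. Averaging over $\eta$, for fixed $u,v$,
\[
\sum_{\eta:\,u,v\notin A}P_\La(\eta)\,|K_{\La\setminus A}^{-1}(u,v)|\le\sum_{\eta:\,u,v\notin A}\frac{Z(\La\setminus A\setminus\{u,v\})}{Z(\La)}\le\frac{Z(\La\setminus\{u,v\})}{Z(\La)}\le C.
\]
So $(1-P_{\La'}/P_\La)_+$ has expectation at most $C\sigma^4$.
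\end{proof}

\subsection{Cutting a box}

\begin{lem}\label{lem:bridge}
Let $R$ be a box with equal sides $n$. Suppose that $\tau$ vanishes on the outer triangles along its top and bottom sides. Then the resamplings of $R$ can be coupled so that, with probability $1-\delta_n$, $\tau$ vanishes on the middle third of the columns.
\end{lem}
\begin{proof}
Consider a line between two columns, at distance at least $\sqrt n$ from the lateral sides, and let $F$ be the set of edges of $R$ crossing it. We claim that $D\cap F=D'\cap F$ can be achieved with probability at least $c$, for any boundary conditions on the lateral sides.

Write $F=F_+\cup F_0\cup F_-$, where $F_\pm$ are the parts within a large fixed distance $r$ of the top and bottom. By Lemma \ref{lem:bulk}, we can make $D$ and $D'$ agree on $F_0$ with probability $1/2$. On this event, we modify $D'$ in two steps.

If $|D\cap F_+|$ and $|D'\cap F_+|$ have different parities, apply the winding map of a parallelogram of width $100$ around $F_0$, with corridors extending outwards. The parities now agree on $F_+$. They agree on $F$ by the hypothesis on $\tau$, hence also on $F_-$. Next, at each end of the line, take one box of width $100$ and height $2r$ on each side of it. Erase the dimers of $D'$ inside these boxes, impose $D\cap F_\pm$, and fill the boxes by Lemma \ref{lem:exist}. The sets to be filled are even. They have no isolated corner, since near each corner they are matched by $D$ or by $D'$.

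The result $D''$ agrees with $D$ on $F$, and determines $D'$ up to boundedly many choices. So the law of $D\cap F$ on our event has mass $1/2$, and is at most $C$ times each of the two marginals. This proves the claim.

Now try lines at spacing $\sqrt n$ in the left quarter, from left to right, revealing only the dimers that cross them. After each trial, the part to the right is a uniform matching of a domain in a smaller box, where the claim holds again. So some trial succeeds with probability $1-e^{-c\sqrt n}$. Do the same from the right. Between the two successful lines the domains coincide, and we use the same matching.
\end{proof}

\begin{prop}\label{prop:mixing}
Let $R$ be a box of size $n$ and aspect ratio at most $10$. Let $\Delta$ be the set of its outer triangles with $\tau=1$. The resamplings of $R$ can be coupled so that, with probability $1-\delta_n$, $\tau$ vanishes on every triangle inside $R$ at distance more than $100\sqrt n$ from $\Delta$.
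\end{prop}
\begin{proof}
Let $m=\lfloor\sqrt n\rfloor$. By Lemma \ref{lem:bulk}, the dimers covering the vertices of depth at least $m$ can be made to agree. Then $\tau$ is constant in this inner region. Given these dimers, (\ref{eq:balanced}) applies to the remaining frame, with $j\ge n^{1/4}$. So we can also make the constant zero, up to probability $\delta_n$.

Further resamplings of fixed sub-boxes do not change the marginals. Place boxes of side $2m$ along the boundary of $R$, about $10m$ apart and about $5m$ from the corners. Apply Lemma \ref{lem:bridge} to each one that does not touch $\Delta$. It provides a line across the frame on which $\tau=0$. The piece of frame between two consecutive lines lies in a box bounded by these lines, by the boundary of $R$ and by the inner region. If this box does not touch $\Delta$, then $\tau$ vanishes on all its outer triangles, and we resample it identically in both configurations.
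\end{proof}

\subsection{Gluing boxes}

Proposition \ref{prop:mixing} yields the following {\em erasing principle}. Let $\tau$ be supported inside a set $U$. Resample in turn a bounded number of boxes $R_i\subset U$, with equal sides of order $n$. With probability $1-\delta_n$, the support of $\tau$ spreads by $O(\sqrt n)$ only. Moreover, $\tau$ ends up zero on every triangle that is at distance at least $cn$ from $U\setminus R_i$ for some $i$.

Each tip $o$ determines an infinite lattice cone, with its apex deleted if $o$ is a hole.

\begin{cor}\label{cor:local}
The plane and each cone carry a state $\omega$ with the following property. Let $A\in\A(B_r(v))$, where $r\le L/200$. If $v$ is at distance at least $10r$ from the tips, let $U$ be a box of side $4r$ centered at $v$. Otherwise, let $U=B_{50r}(o)$, where $o$ is the nearest tip. Then
\[
\|\Pi_UA\Pi_U-\omega(A)\Pi_U\|\le\delta_r\|A\|.
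\]
Here $\omega$ is the state of the cone of the nearest tip, or, in the first case, also that of the plane.
\end{cor}
\begin{proof}
The operator $A$ preserves the fibers of $U$, so we must compare its expectations in their normalized indicator functions. In the first case, such an expectation is the average of a function bounded by $\|A\|$, which depends only on the dimers covering the concentric box of side $2r$. So Lemma \ref{lem:bulk} applies.

In the second case, any two configurations admit a discrepancy in $U$, since the first homology of $U$ relative to its outer boundary vanishes. Erase it on the outer triangles of $B_{20r}(o)$. Resampling this ball then gives the same law inside it.

Hence all the expectations agree up to $\delta_r\|A\|$. Letting $r\to\infty$ in the cone or in the plane defines $\omega$.
\end{proof}

\section{The spectral gap at the Rokhsar--Kivelson point}
\label{sec:gap}

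Let $c_U$ be the indicator that some flippable rhombus lies outside $U$, within distance $300$ of it. It is constant on the fibers of $U$. So $Q_U=c_U(1-\Pi_U)$ is an orthogonal projection, and $1-Q_U$ resamples $U$ when $c_U=1$.

We shall use the following form of Schur's test. If two doubly stochastic kernels are $\delta$-close in total variation from every starting point, then their difference has norm at most $2\sqrt\delta$.

\subsection{Boxes}

\begin{prop}\label{prop:box}
There is $n_0$ such that every box $R$ of aspect ratio at most $10$ satisfies
\[
1-\Pi_R\le C\sum_{R'}(1-\Pi_{R'})\quad\text{and}\quad Q_R\le C\sum_{R'}Q_{R'},
\]
the sums being over the boxes $R'\subset R$ of size at most $n_0$.
\end{prop}
\begin{proof}
We prove the second inequality. The first one is obtained by omitting the constraints. Let $R$ have size $n>n_0$. Split its longer side in the middle third, so that $R=R_1\cup R_2$ with an overlap of width $n^{3/4}$.

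Fix a fiber of $R$ with $c_R=1$. We may assume that $c_{R_1}=1$ on this fiber. After resampling $R_1$, we have $c_{R_2}=1$ with probability $1-\delta_n$, by planting along the side of $R_2$. By Proposition \ref{prop:mixing}, any two configurations of the fiber can be brought into the same fiber of $R_2$ by this resampling. Hence $\|(1-Q_{R_1})(1-Q_{R_2})-\Pi_R\|\le\delta_n$ on the fiber. Since $\|P+P'\|\le1+\|PP'\|$ for orthogonal projections, we obtain
\[
(1-\delta_n)Q_R\le Q_{R_1}+Q_{R_2}.
\]
Apply the induction hypothesis to $R_1$ and $R_2$, and average over $cn^{1/4}$ splittings with disjoint overlaps. The constant grows by a factor $1+O(n^{-1/4})$. The area decreases geometrically along the induction, so the product of these factors is bounded.
\end{proof}

Let $H[U]$ be the sum of the terms of $H_0$ within a suitable bounded distance of $U$. By Theorem \ref{thm:flips}, there is $r_1$ such that $Q_{R'}\le CH[R']$ for all boxes of size at most $n_0$ at distance at least $r_1/10$ from the tips. Indeed, each fiber with $c_{R'}=1$ is connected by paths of flips of bounded length and bounded congestion. We call {\em remote} anything at distance at least $r_1$ from the tips.

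Consider boxes $R\subset R^+$, each with equal sides, such that $R^+$ is at most ten times larger and is at distance at least $r_1/10$ from the tips. Let $P_R$ be the projection that resamples $R$ if $R^+$ contains a remote flippable rhombus at distance at least $3$ from $R$, and does nothing otherwise. Then
\begin{equation}\label{eq:pair}
1-P_R\le CH[R^+].
\end{equation}
To prove this, it suffices to treat rhombi to the left of $R$, the three other directions being alike. Let $J_t$ be the indicator that $t$ is the first column such that a flippable rhombus of $R^+$ lies in the columns up to $t$. Let $R_t\supset R$ be the part of $R^+$ to the right of column $t$. Then $J_t$ is constant on the fibers of $R_t$, and
\[
J_t(1-\Pi_R)\le J_tQ_{R_t}\le C\sum_{R'\subset R_t}J_tQ_{R'}.
\]
The $J_t$ have disjoint supports, so summing over $t$ gives (\ref{eq:pair}).

\subsection{Tips}

\begin{lem}\label{lem:tip}
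Let $o$ be a tip and $n\ge2r_1$. Two configurations in a fiber of $B_n(o)$ with $c_{B_n(o)}=1$ are connected by flips within a distance of $o$ that does not depend on $L$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:box}, any change in a remote box $R$ with equal sides and with $c_R=1$ is realized by flips. So we can plant rhombi successively along a chain of boxes, starting from a remote flippable rhombus. In both configurations, first plant such a chain outwards, until it leaves the region used below. From then on, every change in a remote box is realized by flips: plant a chain from the outermost rhombus to the box, make the change, and undo the chain. In particular, we may use Lemma \ref{lem:push} far from $o$.

Let $e_1,\dots,e_d$ be the edges at $o$ in cyclic order. They divide the cone, minus $o$, into the wedges
\[
W_i=\{ae_i+be_{i+1}:a\ge1,\ b\ge0\}.
\]
The union $W_{i-1}\cup W_i$ consists of half-lines parallel to $e_i$, and only their first vertices have neighbors outside this union. Draw $e_i$ as $(2,0)$, and fix a large $r$. Define {\em operation $i$} as follows. Use Lemma \ref{lem:push} to make all vertices of $W_{i-1}\cup W_i$ with $10r\le x\le20r$ horizontal. Then slide into this band the non-horizontal dimers inside $W_{i-1}\cup W_i$ that lie to its left, rightmost first.

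After operation $i$, all dimers inside $(W_{i-1}\cup W_i)\cap B_{2r}(o)$ are parallel to $e_i$. In particular, none of them joins $W_{i-1}$ to $W_i$. The other dimers in this ball have not changed. So after operations $1,\dots,d$, no dimer of the ball joins two wedges. After a second round, the configuration in $B_r(o)$ depends only on the dimer at $o$, if there is one.

Suppose that $o$ is not a hole, and that its dimer is $e_i$. After one round followed by operation $i$, the vertex $e_{i-1}$ is matched to $e_{i-1}+e_i$. A flip then moves the dimer at $o$ to $e_{i-1}$, and changes the discrepancy $\tau$ on exactly one triangle at $o$. Repeating this at most $2d$ times in one of the two configurations, we make $\tau$ vanish on all triangles at $o$.

Now apply two rounds to both configurations. They then agree in $B_r(o)$, so $\tau$ is constant there. The constant is zero: for a hole, this is because a boundary edge lies in only one triangle. Thus $\tau$ is supported in $B_{Cr}(o)\setminus B_{r-1}(o)$. By the erasing principle, changes in remote boxes make the two configurations equal.
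\end{proof}

\begin{prop}\label{prop:ball}
There is $n_1$ such that $Q_{B_n(o)}\le CH_0$ for all $n=2^jn_1\le L/4$.
\end{prop}
\begin{proof}
Write $Q_n=Q_{B_n(o)}$. Lemma \ref{lem:tip} gives $Q_{n_1}\le CH_0$. For larger $n$, fix a fiber of $B_n(o)$ on which the constraint holds.

Choose a bounded sequence of boxes $R_1,\dots,R_j$ of side $n/100$ in $B_n(o)\setminus B_{n/4}(o)$, from a bounded family that does not depend on the fiber. Let $R_i^+$ be concentric with $R_i$ and nine times larger. We require that $R_1^+$ contain the given rhombus, that each $R_i$ lie in $R_{i+1}^+$ at a positive distance from $R_{i+1}$, and that $R_j$ straddle the boundary of $B_{n/2}(o)$. We also require that the sequence erase $\tau$ outside $B_{n/3}(o)$. This is possible because $B_n(o)$ has straight sides and corners of angle $2\pi/3$, against which boxes can be placed.

By planting, every constraint holds at its turn with probability $1-\delta_n$. So on the fiber,
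\[
\|P_{R_1}\cdots P_{R_j}(1-Q_{n/2})-\Pi_{B_n(o)}\|\le\delta_n.
\]
Taking adjoints, a function $f$ of mean zero on the fiber satisfies
\[
\|(1-Q_{n/2})f\|\le\delta_n\|f\|+\sum_i\|(1-P_{R_i})f\|.
\]
Square this, add $\|Q_{n/2}f\|^2$, sum over the fibers, and use (\ref{eq:pair}). We get
\[
(1-\delta_n)Q_n\le Q_{n/2}+CH[B_{2n}(o)\setminus B_{n/8}(o)].
\]
These annuli have bounded overlap, so the proposition follows by iteration.
\end{proof}

\subsection{The whole surface}

\begin{thm}\label{thm:gap}
For large $L$, each sector consists of one flip class $\Omega_\alpha$ and at most $C$ other configurations, none of which has a remote flippable rhombus. The gap of $H_0$ on $\ell^2(\Omega_\alpha)$ is at least some $\gamma_0>0$ that does not depend on $L$.
\end{thm}
\begin{proof}
Let $\Omega'$ be the set of configurations in the sector that have a remote flippable rhombus. Consider a bounded family of projections, of two kinds. The first are the $P_R$, for boxes of size of order $L$. The second are the $1-Q_{B_n(o)}$, with $L/8\le n\le L/4$. All of them preserve $\Omega'$.

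We choose the family so that any remote flippable rhombus enables some $P_R$. Near a tip, this is done by boxes $R^+$ spanned by $e_{i-1}$ and $e_{i+1}$, with a corner at $\lceil r_1/10\rceil e_i$. As in the previous proof, a bounded chain of boxes leads from an enabled projection to any other one, and enables it with probability $1-\delta_L$.

So from each $D\in\Omega'$, some bounded sequence of our projections acts, up to $\delta_L$, as a sequence of unconstrained resamplings with a fixed final part. We let this part first erase $\tau$ outside the balls $B_{n/2}(o)$, and then resample the balls $B_n(o)$. It makes any two configurations of the sector equal with probability $1-\delta_L$. The resulting law is therefore $\delta_L$-close to uniform.

By Doeblin's criterion, the average $P$ of the projections has gap at least $c$ on $\ell^2(\Omega')$. By (\ref{eq:pair}) and Proposition \ref{prop:ball}, $1-P\le CH_0$. Hence $\Omega'$ lies in one flip class $\Omega_\alpha$, and $\min_a\|(f-a)1_{\Omega'}\|^2\le C\langle f,H_0f\rangle$.

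By (F2), a configuration outside $\Omega'$ is locally staggered away from the tips. It is determined by its restrictions to one remote ball and to bounded neighborhoods of the tips. So there are at most $C$ of them. Those in $\Omega_\alpha$ are within $C$ flips of $\Omega'$, and the inequality extends to $\Omega_\alpha$.
\end{proof}

\begin{rem}
If $T$ is a torus with all degrees equal to $6$ and without holes, any flippable rhombus can be used to plant a remote one. The exceptional configurations are then exactly the staggered ones, as conjectured in \cite{MS}.
\end{rem}

\section{The topological phase}
\label{sec:phase}

Part (i) of Theorem \ref{thm:main} has been proved. We now prove the other parts, with $\gamma=\gamma_0/4$.

\subsection{The spectral flow}

Let $w$ be an even real function of integral $1$ that decays faster than any power, and whose Fourier transform vanishes outside $(-\gamma,\gamma)$. We take the function constructed in \cite{BMNS}. Set $W(t)=\operatorname{sign}(t)\int_{|t|}^\infty w$, and
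\[
\mathcal F_s(A)=\int w(t)e^{itH_s}Ae^{-itH_s}dt,\qquad\mathcal G_s=-\int W(t)e^{itH_s}Ne^{-itH_s}dt.
\]
Define unitaries by $U_s'=i\mathcal G_sU_s$ and $U_0=1$. Integration by parts gives $i[H_s,\mathcal G_s]=N-\mathcal F_s(N)$. With $N_v=\frac14\sum_{\rho\ni v}F_\rho^2$, it follows that
\begin{equation}\label{eq:flow}
U_\e^*H_\e U_\e=H_0+\sum_vY_v,\qquad Y_v=-\int_0^\e U_s^*\mathcal F_s(N_v)U_s\,ds.
\end{equation}

The operator $H_s$ is the restriction of a bounded finite range interaction between spins on the edges of a graph of quadratic growth. So the quasi-locality estimates of \cite{BMNS,NSY} apply, in the following form. Let $A$ act on a set $X$ of edges, and let $0\le s\le1$. If only the terms of $H_s$ and $N$ within distance $r$ of $X$ are kept in the definitions, then $U_s^*AU_s$, $U_sAU_s^*$ and $U_s^*\mathcal F_s(A)U_s$ change by at most $|X|\,\|A\|\,\delta_r$.

Let $Y_{v,r}\in\A(B_r(v))$ be obtained from $Y_v$ by keeping only the rhombi inside $B_r(v)$. Then $\|Y_v\|\le C\e$ and $\|Y_v-Y_{v,r}\|\le\e\delta_r$. Note that $Y_{v,r}$ annihilates every configuration that has no flippable rhombus in $B_r(v)$.

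Fix a sector. Let $\psi^s$ be the positive unit ground state of $H_s$ on $\ell^2(\Omega_\alpha)$, given by the Perron--Frobenius theorem. Assume for now that
\begin{equation}\label{eq:hyp}
\text{the gap of $H_s$ on $\ell^2(\Omega_\alpha)$ is at least $\gamma$ for all $s\in[0,\e]$.}
\end{equation}
Then $\psi^s$ is an eigenvector of $\mathcal F_s(N_v)$. The vector $i\mathcal G_s\psi^s$ is orthogonal to $\psi^s$, and solves the same linear equation as $\partial_s\psi^s$. Hence $\psi^s=U_s\psi^0$. It follows that $Y_v\psi^0=y_v\psi^0$ for some numbers $y_v$, and that $E_\alpha=\sum_vy_v$.

By planting, a sector has at least $e^{cL^2}$ elements. So $\psi^0$ is exponentially close to the normalized indicator of the sector, which is fixed by every $\Pi_U$. By Corollary \ref{cor:local}, $y_v$ is within $\e\delta_L$ of $\lim_r\omega(Y_{v,r})$, computed in the cone of the nearest tip. This limit is within $\e\delta_{d(v)}$ of the corresponding limit $e$ in the plane, where $d(v)$ is the distance from $v$ to the tips. Summing over $v$, we obtain
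\begin{equation}\label{eq:energy}
E_\alpha=e\,|V(\G)|+\sum_oe_o+\e\delta_L,
\end{equation}
where $e_o=O(\e)$ depends only on $\e$ and on the cone of $o$. By planting again, $E_\alpha\le-\e\langle\psi^0,N\psi^0\rangle\le-c\e L^2$. Therefore
\begin{equation}\label{eq:sign}
e\le-c_1\e\quad\text{for some constant }c_1>0.
\end{equation}

\subsection{Stability of the gap}

For $r\le r(v):=\lfloor d(v)/400\rfloor$, let $\Pi_{v,r}$ be the projection of a box of side $4r$ centered at $v$. We take these boxes nested in $r$. Set
\[
\Phi_{v,r}=(1-\Pi_{v,r})(Y_{v,r}-e)(1-\Pi_{v,r}).
\]
We have $\|(Y_{v,r}-e)\psi^0\|\le\e\delta_r$. Corollary \ref{cor:local}, applied to $(Y_{v,r}-e)^2$, then gives $\|(Y_{v,r}-e)\Pi_{v,r}\|\le\e\delta_r$. Consequently,
\begin{equation}\label{eq:approx}
\|Y_v-y_v-\Phi_{v,r}\|\le\e\delta_r,\qquad\Phi_{v,r+1}-\Phi_{v,r}\ge-\e\delta_r(1-\Pi_{v,r+1}).
\end{equation}

The next lemma is where the sign of the perturbation is used. It says that a region without flips, which costs nothing at $\e=0$, is now penalized.

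\begin{lem}\label{lem:head}
If $r_0$ is large, and $d(v)$ is large in terms of $r_0$, then
\[
\Phi_{v,r_0}\ge\frac{c_1\e}4(1-\Pi_{v,r_0})-C(r_0)\,\e\,H[B_{C(r_0)}(v)].
\]
\end{lem}
\begin{proof}
Call a configuration {\em quiet} if it has no flippable rhombus in $B_{r_0}(v)$. Given $f$, subtract from it, on each fiber of the box, its value at some configuration that is not quiet. Write the result as $g=g_0+g_1$, where $g_0$ is the restriction to the quiet configurations. Then $\langle f,\Phi_{v,r_0}f\rangle=\langle g,\Phi_{v,r_0}g\rangle$ and $\|g\|\ge\|(1-\Pi_{v,r_0})f\|$.

By Theorem \ref{thm:flips}, $\|g_1\|^2\le C(r_0)\langle f,H[B_{C(r_0)}(v)]f\rangle$. On the other hand, $Y_{v,r_0}g_0=0$, so (\ref{eq:sign}) gives
\[
\langle g_0,\Phi_{v,r_0}g_0\rangle\ge(-e-\e\delta_{r_0})\|g_0\|^2\ge\frac{c_1\e}2\|g_0\|^2.
\]
Since $\|\Phi_{v,r_0}\|\le C\e$, we get $\langle g,\Phi_{v,r_0}g\rangle\ge\frac{c_1\e}4\|g\|^2-C\e\|g_1\|^2$.
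\end{proof}

Let $V'$ be the set of vertices to which the lemma applies, so that its complement has at most $C(r_0)$ elements. For $v\in V'$, telescope $\Phi_{v,r}$ from $r_0$ to $r(v)$. The first inequality of Proposition \ref{prop:box} gives, for $r_0\ge2n_0$,
\[
\sum_{v\in V':\,r(v)>r}(1-\Pi_{v,r+1})\le Cr^2\Big(\sum_{v\in V'}(1-\Pi_{v,r_0})+C(r_0)\Big),
\]
where the first constant does not depend on $r_0$. Fix $r_0$ so large that $C\sum_{r\ge r_0}r^2\delta_r\le c_1/4$. The increments in (\ref{eq:approx}) are then absorbed by the positive term of Lemma \ref{lem:head}, up to $C\e$. The remainders at $r=r(v)$ have total norm at most $\e\sum_v\delta_{r(v)}\le C\e$. So do the terms $Y_v-y_v$ with $v\notin V'$. By (\ref{eq:flow}),
\[
U_\e^*H_\e U_\e-E_\alpha\ge(1-C\e)H_0-C\e.
\]
Restrict this to the orthogonal complement of $\psi^0$ in $\ell^2(\Omega_\alpha)$. By Theorem \ref{thm:gap}, the gap of $H_\e$ is at least $(1-C\e)\gamma_0-C\e$. This is at least $2\gamma$ if $\e\le\e_0$, for some $\e_0>0$ that does not depend on $L$.

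Hypothesis (\ref{eq:hyp}) holds at $\e=0$, and the gap is continuous in $\e$. Hence (\ref{eq:hyp}) holds for all $\e\le\e_0$. On the exceptional configurations, $H_\e\ge-\e N\ge-C\e$, while $E_\alpha\le-c\e L^2$. This proves (ii), and (\ref{eq:energy}) proves (iii).

\subsection{Observables and loop operators}

The unitary $U_\e$ is the same for all sectors, and $\psi_\alpha=U_\e\psi_\alpha^0$. Let $A$ be as in (iv). It preserves the sectors, so its off-diagonal entries vanish. Up to $\delta_L$, the operator $U_\e^*AU_\e$ lies in $\A(B_{L/200}(v))$. By Corollary \ref{cor:local}, its expectation in $\psi_\alpha^0$ does not depend on $\alpha$, up to $\delta_L$.

For two observables at distance $r$, localize their conjugates in balls of radius $cr$. The second one then commutes with the projection $\Pi_U$ that Corollary \ref{cor:local} attaches to the first. So the expectation of their product factorizes up to $\delta_r$. This proves (iv).

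Finally, take a thin annulus around $\ell$. For each choice of the dimers that are not inside it, the remaining matchings form two classes that differ by $[\ell]$. By (\ref{eq:balanced}), their cardinalities have ratio $1+\delta_L$. Let $X_\ell^0$ be the partial isometry that exchanges their normalized indicators. It acts only near the annulus, and $\|X_\ell^0\psi_\alpha^0-\psi_{\alpha+[\ell]}^0\|=\delta_L$. Let $X_\ell$ be obtained from $U_\e X_\ell^0U_\e^*$ by keeping only the rhombi in the given neighborhood of $\ell$. By quasi-locality, it satisfies (v). This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
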